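# Global dynamics of strongly coupled standard maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Generalized Alignment Index (GALI) has been used to estimate, from a few thousand iterations, the percentage of regular orbits of two coupled standard maps as a function of their coupling $B$. We prove an infinite-time result for the same map. For any fixed kick $0<|K|<2$ and all large $|B|$, the four Lyapunov exponents are nonzero outside a set of volume at most $|B|^{-\alpha}$. In mean, the largest exponent is $\log|B|+o(1)$ and the second tends to a positive constant, the exponent of a random standard map. This determines the decay rates of GALI$_2$, GALI$_3$ and GALI$_4$ on almost all of the phase space at strong coupling. No noise is added and no large value of $B$ is excluded.

## 1. Definition and behavior of GALI

Let $k$ deviation vectors evolve along an orbit of a symplectic map, and let $\hat\nu_1(i),\dots,\hat\nu_k(i)$ be their directions after $i$ iterations. The index introduced in [1] is

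$$\mathrm{GALI}_k(i)=\|\hat\nu_1(i)\wedge\dots\wedge\hat\nu_k(i)\|. \tag{1}$$

In four dimensions the Lyapunov exponents are $\sigma_1\ge\sigma_2\ge-\sigma_2\ge-\sigma_1$. By Oseledets' theorem [4], for almost every orbit and almost all initial vectors,

$$-\lim_{i\to\infty}\frac1i\log\mathrm{GALI}_k(i)=\sigma_1-\sigma_2,\quad 2\sigma_1,\quad 4\sigma_1\qquad(k=2,3,4). \tag{2}$$

On invariant tori the indices stay constant or decay as powers of $i$ [1]. Manos, Skokos and Bountis [2] used this contrast to compute percentages of regular motion. Such a computation cannot show that the limits (2) are positive, because growth observed over a finite time may be cancelled later.

## 2. Dynamical study of the 4D map at strong coupling

The map studied in [2], taken from [3], is

$$\begin{aligned}x_1'&=x_1+x_2', & x_2'&=x_2+\tfrac{K}{2\pi}\sin2\pi x_1-\tfrac{B}{2\pi}\sin2\pi(x_3-x_1),\\ x_3'&=x_3+x_4', & x_4'&=x_4+\tfrac{K}{2\pi}\sin2\pi x_3-\tfrac{B}{2\pi}\sin2\pi(x_1-x_3),\end{aligned}\pmod 1 \tag{3}$$

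with $K=0.5$ fixed and $B$ varied. Let $\gamma(K)$ be the top Lyapunov exponent, with respect to area, of random compositions of

$$G_\theta(u',u)=(u,\;2u-u'+K\sin u\cos\theta)\pmod{2\pi}, \tag{4}$$

where the angles $\theta$ are independent and uniform.

**Theorem.** *There is an absolute constant $\alpha>0$ such that, for every $0<|K|<2$, we have $\gamma(K)>0$ and the following hold for the map (3).*

*(a) There are $\gamma_*>0$ and $B_0$ such that, for $|B|\ge B_0$, the set where $\sigma_1\ge\frac12\log|B|$ and $\sigma_2\ge\gamma_*$ has volume at least $1-|B|^{-\alpha}$.*

*(b) As $|B|\to\infty$, $\ \sigma_1-\log|B|\to0$ and $\sigma_2\to\gamma(K)$ in $L^1$.*

Thus regular orbits occupy a volume at most $|B|^{-\alpha}$. Up to errors tending to zero in mean, the rates (2) are

$$\log|B|-\gamma(K),\qquad 2\log|B|,\qquad 4\log|B|.$$

By Pesin's formula [5], the metric entropy is $\log|B|+\gamma(K)+o(1)$.

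By Fubini's theorem, the regular fraction is at most $|B|^{-\alpha/2}$ on all sections $(x_3,x_4)=\mathrm{const}$ outside a set of sections of measure $|B|^{-\alpha/2}$. The threshold $B_0$ is not explicit, and we make no claim about the particular section or the range $B\le2.5$ computed in [2]. For $K=0$ the total momentum is conserved and $\sigma_2=0$.

For a single standard map at large parameter, positive metric entropy was proved by OpenAI [6] and made quantitative by Slijepčević [7]. For coupled maps, Blumenthal, Xue and Yang [8] estimated all exponents in the presence of noise, when every degree of freedom is strongly unstable. Berger and Carrasco [9] treated a standard map driven, without feedback, by an Anosov map. In (3) only the relative coordinate is strongly unstable. The centre of mass is kicked at a fixed strength and acts back on it.

The plan of our proof comes from [6, 7]: a measure of lost growth, a bound on cancellations from nested tests at matched scales, a product estimate across stretches of fast growth, and a quadratic inequality between scales. Those papers deal with $2\times2$ matrices and use the geometry of the hyperbolic plane, so we use none of their results. Three ingredients are new here:

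- a cancellation test based on the centre of mass (Sect. 4);
- a product estimate that includes the weakly unstable direction (Sects. 5 and 6);
- an induction on scales that does not use the hyperbolic plane (Sect. 7).

## 3. Deviation vectors along a line of initial conditions

With $u=\pi(x_1+x_3)$ and $v=\pi(x_3-x_1)$, the map becomes

$$u_{t+1}-2u_t+u_{t-1}=K\sin u_t\cos v_t,\qquad v_{t+1}-2v_t+v_{t-1}=K\cos u_t\sin v_t+B\sin2v_t .$$

We let it act on $z_t=(u_{t-1},v_{t-1},u_t,v_t)\in(\mathbb R/2\pi\mathbb Z)^4$. This is a finite linear cover of (3), with the same exponents. The symbols $\mathbb P$ and $\mathbb E$ refer to normalized volume.

Put $a_t=2+K\cos u_t\cos v_t$ and $b_t=-K\sin u_t\sin v_t$. Deviation vectors satisfy

$$\xi^u_{t+1}+\xi^u_{t-1}=a_t\xi^u_t+b_t\xi^v_t,\qquad \xi^v_{t+1}+\xi^v_{t-1}=b_t\xi^u_t+(a_t+2B\cos2v_t)\xi^v_t .$$

Write $\xi(t)=(\xi_{t-1},\xi_t)\in\mathbb R^4$, $\xi(t+1)=A_t\xi(t)$ and $A_{i,k}=A_{k-1}\cdots A_i$. These matrices preserve

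$$\omega(\xi,\xi')=\xi_{t-1}\cdot\xi'_t-\xi_t\cdot\xi'_{t-1}=\xi\cdot J\xi'.$$

Time reversal preserves the equations and changes the sign of $\omega$, so every statement below has a backward version.

Let $M=2|B|+5$ and $w_t=\log(2|B\cos2v_t|+5)$. The matrix $A_t$ is a rank-one matrix of norm $2|B\cos 2v_t|$ plus a matrix of norm at most 5. Hence

$$\|A_t^{\pm1}\|\le e^{w_t}\le M,\qquad\|\Lambda^2A_t\|\le5e^{w_t}. \tag{5}$$

Both $A_t$ and $\Lambda^2A_t$ change by at most $CM|\delta|$ under a complex displacement $|\delta|\le1$ of $z_t$.

Throughout, $c>0$ is a sufficiently small absolute constant, and $O(c)$ in an exponent has an absolute implied constant. Constants $C$ may depend on $K$ and $c$, and $M$ is large in terms of both. We write $\mu$ for any quantity $M^{-1+O(c)}$.

**The defect.** A time is *critical* if $\min(|\cos2v|,|\sin v|,|\sin u|)\le M^{-c}$. Let $\psi\in[0,1]$ be an $M$-Lipschitz function equal to 1 there and to 0 where this minimum exceeds $2M^{-c}$. Then $\mathbb E\psi\le CM^{-c}$. Define

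$$d(i,k)=\sum_{i\le t<k}\Big(\psi(z_t)+\frac{w_t}{\log M}\Big)-\log_M\|A_{i,k}\| .$$

The defect $d$ is superadditive and lies in $[0,2(k-i)]$. As a function of $z_i$ it is $M^{O(k-i)}$-Lipschitz. Since $\psi(z_t)+w_t/\log M\ge1-2c$, the bound $d(0,n)\le cn$ implies

$$\|A_{0,n}\|\ge M^{n-O(c)n},\qquad s_2(A_{0,n})\le M^{O(c)n},$$

where $s_2$ is the second singular value.

We use two elementary facts.

- **(F1)** If $|A\xi|\ge\sigma|\xi|$, the sine of the angle between $A\xi$ and the most expanded output direction of $A$ is at most $s_2(A)/\sigma$. The same holds for covectors $\varphi A$ and the most expanded input direction.
- **(F2)** If a nonnegative sequence has sum $\Sigma$, at most $2\Sigma/\tau$ indices lie in some interval on which its average exceeds $\tau$.

**Good times.** For a solution $\zeta$ on $[0,n]$, define the *loss*

$$e_t=\psi(z_t)+\frac{w_t}{\log M}-\log_M\frac{|\zeta(t+1)|}{|\zeta(t)|}\ge0 .$$

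If $g$ is the most expanded unit input vector of $A_{0,n}$ and $|\zeta(0)|=1$, then

$$\sum e_t\le d(0,n)-\log_M|g\cdot\zeta(0)|.$$

A time $j\in[5,n-5]$ is *good* if $e$ has average at most $c$ on every interval containing $j$. By (F2), at most $2\sum e_t/c+10$ times are not good.

If $j$ is good, then for $l\le l'$

$$|\zeta(l')|\ge M^{\,l'-l-O(c)(1+|l-j|+|l'-j|)}\,|\zeta(l)| . \tag{6}$$

For $|l-j|\le3$ the time $l$ is not critical. Moreover $\zeta(l)$ makes an angle $O(\mu)$ with the $v_l$-axis, because its other components are $O(|\zeta(l-1)|)$.

**The centre plane.** Let $\chi$ be a solution with $\omega(\zeta,\chi)=0$. Put $Y=\zeta\wedge\chi$ and $|\bar\chi|=|Y|/|\zeta|$. This is the norm of $\chi$ in the plane $\{\omega(\zeta,\cdot)=0\}/\mathbb R\zeta$, on which $A_t$ has determinant one. By (5),

$$\big|\log|\bar\chi(t+1)|-\log|\bar\chi(t)|\big|\le\log5+e_t\log M. \tag{7}$$

In particular $Y$ also satisfies (6).

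For $l$ within distance 2 of a good time, put

$$\rho_l=\chi^v_l/\zeta^v_l,\qquad\hat\chi=\chi-\rho_l\zeta,\qquad x_l=(\hat\chi^u_{l-1},\hat\chi^u_l),\qquad\lambda_l=\hat\chi^u_l .$$

Then $\hat\chi^v_l=0$, and $\omega(\zeta,\hat\chi)=0$ gives $\hat\chi^v_{l-1}=O(\mu|\bar\chi|)$. Hence $|x_l|=(1+O(\mu))|\bar\chi(l)|$, and $\omega$ is the determinant in the coordinates $x_l$. The linearized equations give

$$\rho_{l+1}-\rho_l=\frac{b_l\lambda_l-\hat\chi^v_{l-1}}{\zeta^v_{l+1}},\qquad x_{l+1}=\begin{pmatrix}0&1\\-1&a_l\end{pmatrix}x_l+O(\mu|x_l|). \tag{8}$$

We now vary the initial point along a line $z_0+s\zeta(0)$, keeping $\zeta(0)$ and $\chi(0)$ fixed. Thus $\zeta_s(t)=\partial_sz_t$.

**Lemma 1.** *There is an absolute constant $A$ with the following property. Let $j$ be good at $s=0$, let $l\le j$ and $0<\vartheta\le1$. For complex $s$ with $|s||\zeta(l)|\le\vartheta M^{-Ac(j-l+1)}$ and all $l'\le l+1$, the vectors $\zeta_s(l')$ and $Y_s(l')$ differ from their values at $s=0$ by a relative error at most $\vartheta/10$.*

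*Proof.* Assume this on the whole disc at all times $t<l'$. The orbit is then displaced by at most $2|s||\zeta(t)|$ at time $t$. Variation of constants and two applications of (6) give

$$\frac{|\zeta_s(l')-\zeta(l')|}{|\zeta(l')|}\le C\sum_{t<l'}\frac{M^{l'-t}|s||\zeta(t)|^2}{|\zeta(l')|}\le|s||\zeta(l)|\,M^{O(c)(j-l+1)} .$$

The same computation applies to $Y$, with $\Lambda^2A_t$ in place of $A_t$. ∎

**Lemma 2.** *Let $r_1>\dots>r_m$ be powers of two, $r_{m+1}=0$, and let $\mathcal F$ lie in an interval of length $\ell\ge r_1$. Suppose that, for each $k$ and each dyadic interval $Q$ of length $r_k$, the set $\mathcal F\cap Q$ is covered by intervals of length at least $r_{k+1}$ and total length at most $pr_k$. Then $|\mathcal F|\le3\ell(3p)^m$.*

*Proof.* The total length of the dyadic intervals meeting $\mathcal F$ is multiplied by at most $3p$ at each stage. ∎

## 4. Cancellation of growth

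In this section $n\ge M^{c/10}$, and $\Xi$ denotes any factor $M^{O(c)n}$.

On a line with unit direction $\zeta(0)$, let $g_s$ be the most expanded input vector of $A_{0,n}$, and put

$$R_s(\chi)=\frac{g_s\cdot\chi(0)}{g_s\cdot\zeta(0)}.$$

The function $\Omega(v)=\sin v/\cos2v$ satisfies

$$\Omega''(v)=\frac{\sin v\,(8+4\cos2v-\cos^22v)}{\cos^32v},$$

so $|\Omega''|=M^{O(c)}$ at noncritical times.

**Lemma 3.** *Let $j\le n/2$ be good at $s=0$, let $Z=|\zeta(j)|$ and $\omega(\zeta,\chi)=0$. Consider the real $s$ such that $Z|s|\le M^{-1/7}$, the time $j$ is good at $s$, and $|g_s\cdot\zeta(0)|\ge M^{-cn}$. For these $s$, the function $R_s(\chi)$ equals an affine function of $s$ plus*

$$P(\chi)s^2+O\Big(M^{O(c)}|\bar\chi(j)|\big(M^{-1}Z^2|s|^3+M^{-2}Z^{-1}\big)\Big),\qquad P(\chi)=-\frac{K\sin u_j\,\Omega''(v_j)\,\zeta^v_j\lambda_j}{4B}.$$

*In particular $|P(\chi)|=M^{-1+O(c)}Z|\lambda_j|$.*

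*Proof.* Put $\rho_l=\varphi_l\chi_s(l)/\varphi_l\zeta_s(l)$, with unit covectors $\varphi_l$ chosen as follows:

- for $j-1\le l\le j+2$, take the coordinate $v_l$;
- for $l<j-1$, take the direction of $\zeta_0(l)$;
- for $j+2<l<n$, take the direction of $\zeta_s(l)$;
- for $l=n$, take the most expanded output direction of $A_{0,n}$ at $s$.

Then $\rho_0$ is constant and $\rho_n=R_s(\chi)$. Each increment is

$$\rho_{l+1}-\rho_l=\pm\frac{(\varphi_{l+1}A_l\wedge\varphi_l)\,Y_s(l)}{\varphi_l\zeta_s(l)\;\varphi_{l+1}\zeta_s(l+1)} .$$

By (6) it is at most $M^{O(c)(1+|l-j|)}|\bar\chi(l)|/|\zeta(l)|$. For $l=j\pm1$ the large entry of $A_l$ drops out of the numerator, which gains a factor $\mu$.

By (6) and (7) at the parameter $s$, the increments with $l>j$ sum to $O(\mu^2|\bar\chi(j)|/Z)$. For $l<j$ the bounds hold on the complex discs of Lemma 1. Cauchy's estimate then shows that these increments sum to an affine function plus $O(\mu^2|\bar\chi(j)|Zs^2)$.

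It remains to treat $l=j$. By Lemma 1 with $l=j-1$, the vectors $\zeta(j)$ and $Y(j)$ vary by a relative error $O(\mu)$. Hence $u_j$ varies by $O(\mu)$, and $v_j(s)=v_j+s\zeta^v_j+O(\mu)$. By (8) the increment is

$$-\frac{K\sin u_j\,\lambda_j}{2B\zeta^v_j}\,\Omega(v_j+s\zeta^v_j)+O(\mu^2|\bar\chi(j)|/Z).$$

Taylor's formula completes the proof. ∎

**Lemma 4.** *Let $r=M^{-n/4}$, and consider only points with $d(0,n)\le cn$.*

*(i) At two such points within distance $Cr$, the vectors $g$ make an angle at most $\Xi r$.*

*(ii) Let $e,\zeta$ be unit vectors with $|g\cdot e|\ge\frac12$ and $|g\cdot\zeta|\le\Xi r$ at one such point $z$. At such points $z+s\zeta$ with $|s|\le Cr$, the vector $g/(g\cdot e)$ is affine in $s$ up to an error $\Xi r^{9/5}$.*

*Proof.* Let $|g\cdot\zeta|\le\tau\le1$ and $|g\cdot e|\ge\frac12$ at $z$. By (F1), $g$ is within $\Xi M^{-l}$ of the most expanded input direction of $A_{0,l}$. Therefore $|\zeta(l)|\le\Xi+\tau M^l$. Also $|e(l)|\ge M^l/\Xi$.

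Put $r_l=M^{-Acn}\min(M^{-l/2},M^{-l}/\tau)$, with $A$ a large absolute constant. For complex $|s|\le r_l$, the displacement $\delta_t$ of the orbit satisfies

$$\delta_t\le|s||\zeta(t)|+C\sum_{t'<t}M^{t-t'}\delta_{t'}^2 .$$

Induction gives $\delta_t\le\Xi|s|+2M^{t-l-Acn}$ for $t\le l$. So $A_{0,t}$ changes by at most $M^{t-Acn/3}$, and $\|\Lambda^2A_{0,t}\|\le(6M)^t$ on the disc.

Let $\varphi_l$ be the direction of $e(l)$ at $z$, and put $g_l(s)=\varphi_lA_{0,l}/(\varphi_lA_{0,l}e)$. This function is holomorphic for $|s|\le r_l$, and the increment formula of Lemma 3 gives $|g_l-g_{l-1}|\le\Xi M^{-l}$ there. At a real point of the disc with $d(0,n)\le cn$, (F1) puts $g_l$ within an angle $\Xi M^{-l}$ of $g$.

For (i), take $\tau=1$ and the largest $l$ with $r_l\ge2Cr$. By Cauchy's estimate each increment has derivative at most $\Xi$.

For (ii), take $\tau=\Xi r$ and $l=\lfloor9n/20\rfloor$. Now $r_t=M^{-t/2-Acn}$ for $t\le l$, so each increment has second derivative at most $\Xi$. ∎

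Let $g^+$ and $g^-$ be the most expanded input vectors of $A_{0,n}$ and $A_{-n,0}^{-1}$.

**Proposition 5.**

$$\mathbb P\big\{d(-n,0)\le c^4n,\ \ d(0,n)\le c^4n,\ \ |\omega(g^+,g^-)|\le M^{-n/2}\big\}\le e^{-n}.$$

*Proof.* Superscripts $\pm$ refer to the forward and backward evolution from time 0. We distinguish two cases by the angle between $g^+$ and $g^-$, and put $m=\lfloor c^2n/200\rfloor$.

*Case 1: the sine of the angle is at most $M^{-c^2n}$.* Some coordinate vector $\zeta$ has $|g^\pm\cdot\zeta|\ge\frac13$. We work on the circles parallel to it. At the points in question,

$$|R^+_s(\chi)-R^-_s(\chi)|\le CM^{-c^2n}|\chi(0)|, \tag{9}$$

and only $O(c^3n)$ times on each side are not good.

Let $j$ be a good forward time and $i$ a good backward time. Put $Z^+=|\zeta^+(j)|$, $Z^-=|\zeta^-(i)|$, $Z=\max Z^\pm$ and $\mathcal N(\chi)=|\bar\chi^+(j)|+|\bar\chi^-(i)|$. Call $(j,i)$ a *test* if $Z^\pm\ge M^{-0.51}Z$ and some nonzero $\chi(0)\perp\zeta$ with $\omega(\zeta,\chi)=0$ satisfies

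$$|P^+(\chi)-P^-(\chi)|\ge M^{-1.05}Z\,\mathcal N(\chi). \tag{10}$$

We claim that, if $M^{-1/2}\le Z^+/Z^-\le M^{1/2}$ and the times $j+t$, $i+t$ are good for $t=0,1,2$, then one of the three pairs $(j+t,i+t)$ is a test.

Suppose not, and assume by symmetry that $Z^+\ge Z^-$. Write $\tau$ for any quantity $M^{-0.05+O(c)}$. By Lemma 3, the failure of (10) gives numbers $|k_t|\le M^{O(c)}$ such that

$$\lambda^+_{j+t}=k_t\lambda^-_{i+t}+O(\tau\mathcal N)\qquad(t=0,1,2)$$

for every $\chi$ in the centre plane. Put $x=(\lambda^+_j,\lambda^+_{j+1})$ and $y=(\lambda^-_i,\lambda^-_{i+1})$. By (8), $\mathcal N\asymp|x|+|y|$. Hence $x=\operatorname{diag}(k_0,k_1)y+O(\tau|y|)$.

Up to $O(\mu)$, the determinant is $\omega$ in the coordinates $x$ and $-\omega$ in the coordinates $y$. So $k_0k_1=-1+O(\tau)$. With $a^+=a^+_{j+1}$ and $a^-=a^-_{i+1}$, the relation for $t=2$ and (8) give

$$a^+k_1y_2-k_0y_1=k_2(a^-y_2-y_1)+O(\tau|y|)\qquad\text{for all }y .$$

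Thus $k_2=k_0+O(\tau)$ and $a^+k_1=a^-k_0+O(\tau)$. Multiplying by $k_1$ gives $a^+k_1^2+a^-=O(\tau)$. This is impossible, since $a^\pm\ge2-|K|>0$. The claim follows.

Each $j\in[c^2n/8,c^2n/4]$ has a partner $i\le c^2n/3$ with $M^{-1/2}\le Z^+/Z^-\le M^{1/2}$, because one step multiplies norms by at most $M$. By (6), each $i$ is the partner of at most two good $j$. Discard the $O(c^3n)$ values of $j$ for which one of the six times in the claim is not good, and keep every tenth of the rest.

This gives $m$ tests $(j_k,i_k)$ with both indices increasing. Let $r_k$ be the power of two with $\frac12M^{-1/6}<r_kZ\le M^{-1/6}$ for the $k$th test. Then $r_{k+1}\le r_k/M$. The increasing sequences $j_k$, $i_k$ and $-\log_2r_k$ can be chosen in at most $(Cn\log M/m)^{3m}\le(\log M)^{4m}$ ways.

Fix one choice, and let $\mathcal F$ be the set of parameters realizing it. In a dyadic interval $Q$ of length $r_k$, take a point of $\mathcal F$ as origin, and take $\chi$ from (10) at that point. Apply Lemma 3 on both sides. Its error terms, and by (7) also the bound (9), are at most $M^{-1.15}Z\mathcal Nr_k^2$.

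So on $\mathcal F\cap Q$ a quadratic polynomial with leading coefficient at least $M^{-1.05}Z\mathcal N$ is bounded by $CM^{-1.15}Z\mathcal Nr_k^2$. Hence $\mathcal F\cap Q$ lies in two intervals of length $CM^{-1/20}r_k$. Lemma 2 and Fubini's theorem bound the probability of Case 1 by

$$C\big(CM^{-1/20}(\log M)^4\big)^m\le e^{-2n}.$$

*Case 2: the sine exceeds $M^{-c^2n}$.* Divide the torus into cubes of side comparable to $r=M^{-n/4}$. In a cube that meets the event, choose a point $z_*$ of the event. Put $e=g^+(z_*)$ and $\chi=Je$. Let $\zeta$ be the normalized component of $g^-(z_*)$ orthogonal to $e$. Then $\omega(\zeta,\chi)=0$ and $|\zeta\wedge\chi|\ge\frac12$.

By Lemma 4(i), at every point $z$ of the event in this cube,

$$|g^-\cdot\zeta|\ge\tfrac12M^{-c^2n},\qquad|g^+\cdot\zeta|\le\Xi r .$$

Put $E_z=Jg^+/(g^+\cdot e)$, and regard $R^-_z=g^-/(g^-\cdot\zeta)$ as a covector. Both vary by at most $\Xi r$, and the hypothesis on $\omega(g^+,g^-)$ gives $|R^-_z(E_z)|\le\Xi r^2$. Therefore

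$$R^-_z(\chi)=-R^-_{z_*}(E_z-\chi)+O(\Xi r^2).$$

By Lemma 4(ii), on each line parallel to $\zeta$ the right side is affine up to $\Xi M^{-0.45n}$.

Only $O(c)n$ backward times are not good. By (8), one of any two consecutive good times has $|\lambda_i|\ge|\bar\chi(i)|/C$. So there are $m$ such times in $[0.3n,0.34n]$, at least ten apart.

At these times $|P^-(\chi)|\ge M^{-1.05}Z^-|\bar\chi(i)|$, and $\Xi M^{-0.45n}$ is smaller than the error term of Lemma 3. The covering argument of Case 1 applies, using the backward side alone. It bounds the relative measure of the event in each cube by $e^{-2n}$. ∎

**Corollary 6.** *There is a constant $C_1\ge1$ such that, in a time window of length $\ell\ge M^{c/5}$ and outside probability $C\ell e^{-\sqrt\ell}$, all $i<t<k$ satisfy*

$$d(i,k)\le C_1\big(d(i,t)+d(t,k)+\sqrt\ell\,\big). \tag{11}$$

*Proof.* Exclude the events of Proposition 5 with all centres in the window and all $n\ge\sqrt\ell$. Put $D=d(i,t)+d(t,k)$ and $n=\lceil\max(D/c^4,\sqrt\ell)\rceil$.

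If $n>\min(t-i,k-t)$, then $d(i,k)\le D+2n$ by (5).

Otherwise both windows of length $n$ adjacent to $t$ have defect at most $c^4n$. Moreover,

$$\frac{\|A_{t,k}\|}{\|A_{t+n,k}\|}\ge M^{(1-2c)n-2D}.$$

By (F1), the most expanded input vector of $A_{t,k}$ is within $\Xi M^{-n}$ of $g^+$. The same holds backward.

By symplecticity, the most expanded output direction of $A_{i,t}$ is $J$ times the most expanded input direction of its inverse. Hence

$$\|A_{i,k}\|\ge\tfrac12M^{-n/2}\|A_{i,t}\|\,\|A_{t,k}\|,$$

and again $d(i,k)\le D+2n$. ∎

## 5. The centre of mass as a random standard map

Let $\mathcal G_T$ be the logarithmic growth of a tangent vector under $T$ random steps of (4).

**Lemma 7.** *We have $\gamma(K)>0$, and there are $\gamma_1,c_2>0$ such that:*

*(i) for every initial point and direction, $\mathrm{Prob}(\mathcal G_T<2\gamma_1T)\le Ce^{-c_2T}$;*

*(ii) the area average of $\sup_{\rm directions}\mathrm E\,|\mathcal G_T/T-\gamma(K)|$ tends to zero as $T\to\infty$.*

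*Proof.* We follow the usual argument for expansion on average (compare [12]). It relies on the following theorem [10, 11]. If independent, identically distributed area-preserving diffeomorphisms all preserve an ergodic measure $\nu$ and have zero exponents, then almost all of them preserve one common probability measure on the projective bundle, with projection $\nu$.

The four points with $\sin u'=\sin u=0$ form three periodic orbits common to all $G_\theta$. From any other point, the law after three steps is absolutely continuous.

The maps $G_\theta^{-1}G_{\theta'}$ are the shears $(u',u)\mapsto(u'-\tau\sin u,u)$. A set invariant under all $G_\theta$ is invariant under these shears, so it depends only on $u$. Applying $G_\theta$ shows that it also depends only on $u'$. So area is ergodic. The ergodic stationary measures $\nu$ are therefore area and the three periodic measures, and each is preserved by every $G_\theta$.

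No measure on the projective bundle over such a $\nu$ is preserved by almost all $G_\theta$. Indeed, it would be preserved by the shears. Since $\cos u\ne0$ almost everywhere, recurrence would force it to live on the direction $\partial_{u'}$, and $G_\theta$ moves this direction. So all four top exponents are positive.

Every stationary measure on the projective bundle over $\nu$ has the top exponent as its mean growth. Otherwise the contracting Oseledets line would be independent of the noise, and its graph would carry a common invariant measure.

Let $4\gamma_1$ be the least of the four exponents. Limits of time averages are stationary. By compactness, some $T_0$ has $\mathrm E\,\mathcal G_{T_0}\ge3\gamma_1T_0$ for all initial data. Azuma's inequality gives (i).

For (ii), start from area with any measurable field of directions, possibly depending on $T$. The same limiting argument gives $\mathrm E\,\mathcal G_T/T\to\gamma(K)$. Also $\mathcal G_T$ is at most the logarithm of the norm of the derivative, and that logarithm divided by $T$ tends to $\gamma(K)$ in $L^1$. These two facts give (ii). ∎

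Let $\zeta(0)$ and $\chi(0)$ be distinct coordinate vectors with $\omega(\zeta,\chi)=0$, and vary the initial point along $\zeta(0)$. A *block* $[t,t+T)$ is *good* if the times $t,\dots,t+T$ are good. Its *centre growth* is $\log(|\bar\chi(t+T)|/|\bar\chi(t)|)$. Divide the circle into equal arcs of length $\iota\asymp M^{-1/6}$.

**Lemma 8.** *Let $T\le(\log\log M)^2+1$. Let $Q$ be an interval containing a parameter $s_0$ at which $t$ is good and $\iota/8\le|Q||\zeta(t)|\le\iota$. Given $T$ arcs, consider the $s\in Q$ for which the block is good and $v_{t+1},\dots,v_{t+T}$ lie in these arcs.*

*(i) These parameters are covered by intervals of total length at most $2(\iota/2\pi)^T|Q|$. An interval covering such an $s$ has length at least $\iota/(2|\zeta_s(t+T)|)$.*

*(ii) The centre growth at $s$ differs by $O(1)$ from $\mathcal G_T$, started from the values of $(u_t,u_{t+1})$ and $x_{t+1}$ at $s_0$ and driven by any angles in these arcs.*

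*Proof.* Let $I$ be an interval containing a parameter at which $l$ is good and $|I||\zeta(l)|\asymp\iota$. By Lemma 1, $\zeta^v_{l+1}$ is constant on $3I$ up to a relative error $M^{-1/7}$. By (6), $v_{l+1}$ makes at least $M^{1/2}$ turns on $I$.

So the preimage of an arc is covered by intervals mapped onto that arc, of total length at most $(1+CM^{-1/7})(\iota/2\pi)|I|$. Discard those on which $l+1$ is never good, and repeat.This gives (i). For (ii), note that $u$ follows (4) exactly, with $\theta=v$, and that $x$ follows its derivative up to the error in (8). The initial data and the angles are accurate to $M^{-1/7}$, and errors grow by at most $e^{CT}$. ∎

From now on $T=\lceil(\log\log M)^2\rceil$, except in the proof of part (b) of the Theorem. A good block is *slow* if its centre growth is less than $\gamma_1T$.

**Corollary 9.** *Divide $[0,n)$ into blocks, where $n\ge M^{c/10}$. The probability that at least $m=\lceil n(\log M)^{-3}\rceil$ blocks are slow is at most $Ce^{-m}$.*

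*Proof.* Record the starting times $t_k$ of $m$ slow blocks, and the powers of two $r_k$ with $\iota/8<r_k|\zeta(t_k)|\le\iota/4$. There are at most $(\log M)^{8m}$ possibilities. For each of them, Lemmas 7(i) and 8 give the hypothesis of Lemma 2 with $p=Ce^{-c_2T}$. Finally, $3p(\log M)^8\le e^{-1}$. ∎

## 6. Near independence across a stretch of fast growth

Put $\eta=(\log M)^{-4}$ and $\kappa=\gamma_1/3$. We write $\Theta$ for any factor $e^{O(T)}$. Such factors dominate powers of $\log M$ and are $M^{o(1)}$.

**Proposition 10.** *Let $n\ge M^{c/10}$, and let $F,G$ be functions with values in $[0,1]$ and Lipschitz constant at most $e^{\kappa n/8}$. Then*

$$\mathbb E\big[F(z_0)G(z_n);\ d(0,n)\le\eta n\big]\le\Theta\,\mathbb EF\,\mathbb EG+e^{-\sqrt n}.$$

*Proof.* *Growth of a Lagrangian plane.* Suppose $d(0,n)\le\eta n$. Some coordinate vector $\zeta(0)$ has total loss at most $\eta n+1$. Let $\chi(0)$ be the other coordinate vector with the same time index. The plane $L_t=\operatorname{span}(\zeta(t),\chi(t))$ is Lagrangian.

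Define $L'_t$ in the same way, backward from time $n$. We fix one of the sixteen possible choices and discard the events of Corollary 9 in both directions.

Call a time *spoiled* if its block is incomplete, not good or slow, and put

$$e^*_l=(e_l+\mathbf 1_{\{l\text{ spoiled}\}})\log M .$$

Then $\sum e^*_l\le CTn(\log M)^{-2}$.

The smaller singular value of $A_{i,k}$ on $L_i$ is at least $e^{-\sum w_l}|Y(k)|/|Y(i)|$. By (7), it is therefore at least

$$\exp\Big(\gamma_1(k-i)-C\sum_{i\le l<k}e_l^*-CT\Big). \tag{12}$$

Fix a small $\epsilon_0=\epsilon_0(K)$. Call $t$ *central* if it starts a block in $[n/4,3n/4]$ and if, for both time directions, $e^*$ has average at most $\epsilon_0$ on every interval containing $t$. By (F2), at least half of the block starts in this range are central. Averaging over $t$, it suffices to prove the estimate on the event that one given $t$ is central.

No time within $(\log M)/2\epsilon_0$ of $t$ is spoiled. We call this range the *clean zone*.

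*Transversality.* Up to an angle $O(\mu)$, the plane $L_t$ is spanned by the $v_t$-axis and the centre vector $x_t$. Likewise $L'_t$ is spanned by the $v_{t-1}$-axis and a centre vector $x'_t$. By (8), the product of the centre matrices over the block at $t$ expands $x_t$ and contracts $x'_t$, each by a factor at least $e^{\gamma_1T}/2$. This product has norm at most $e^{CT}$. Hence $L_t$ and $L'_t$ make an angle at least $1/\Theta$.

*Unstable discs.* For this step shift time so that $t=0$, and let $-t\le i\le k\le0$. Let $\Pi_i$ be the orthogonal projection on $L_i$, and let $\Phi(i,k)$ be the backward propagator from $L_k$ to $L_i$. For small $\epsilon_0$, (12) gives

$$\|\Phi(i,k)\|\le\Theta e^{-2\kappa(k-i)+\kappa|k|/20}, \tag{13}$$

and $M^2\le e^{\kappa|k|/20}$ outside the clean zone. By symplectic duality, (13) also bounds the forward propagator on the quotient $\mathbb R^4/L$.

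Put $\Sigma_k=\Pi_{k+1}A_k(1-\Pi_k)$. Then

$$\|\Phi(k,k+1)\Sigma_k\|\le\Theta e^{\kappa|k|/20}.$$

Outside the clean zone this follows from (5). Inside it, a unit vector orthogonal to $L_k$ has $v_k$-component $O(\mu)$. Its image is therefore $O(M^{O(c)})$ times the unit vector along $\zeta(k+1)$, plus $O(1)$, and $\Phi$ contracts that unit vector by $\mu$.

Consider the linear problem

$$\delta_{i+1}=A_i\delta_i+N_i,\qquad\delta_{-t}\in L_{-t},\qquad\Pi_0\delta_0=y .$$

Solve forward for $\delta^\perp=(1-\Pi)\delta$, and then use

$$\Pi_i\delta_i=\Phi(i,0)y-\sum_{i\le k<0}\Phi(i,k+1)\big(\Sigma_k\delta_k^\perp+\Pi_{k+1}N_k\big).$$

If $|y|\le1$ and $|N_i|\le e^{-3\kappa|i|/2}$, geometric summation gives $|\delta_i|\le\Theta e^{-\kappa|i|}$. For $i<0$ in the clean zone, the $v$-equation also gives

$$|\delta v_i|\le\mu\,(|\delta_i|+|\delta_{i+1}|+|N_i|).$$

So the solution operator $\mathcal S$ has norm at most $\Theta$, with the above weight on $N$ and with

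$$\|\delta\|=\sup_ie^{\kappa|i|}|\delta_i|+\sup_{i<0,\ i\text{ clean}}e^{\kappa|i|}M^{1/2}|\delta v_i| .$$

For a true neighbouring orbit, $N_i=N_i(\delta_i)$ is the nonlinear remainder of the map. Its derivative has rank at most two and satisfies

$$|DN_i(\delta_i)\delta_i'|\le C\big(M|\delta v_i||\delta' v_i|+|\delta_i||\delta'_i|\big)\le Ce^{-1.9\kappa|i|}\|\delta\|\,\|\delta'\| .$$

Hence $\mathcal K=\mathcal S\circ DN(\delta)$ is a sum of operators of rank at most two, whose norms add up to at most $\Theta\|\delta\|$.

Take $\varrho=e^{-C'T}$ with $C'$ large. For $|y|\le\varrho$, the equation $\delta=\mathcal S(y,N(\delta))$ is a contraction problem, and its solution has $\|\delta\|\le\Theta|y|$. The points $z+\delta_0$ form a graph over the $\varrho$-ball of $L_0$, with slope at most $\Theta\varrho$.

We also need bounded distortion. Block elimination shows that the determinant of the linear problem is $\pm\det(\Pi_0A_{-t,0}|_{L_{-t}})$. Along the displaced orbit it is multiplied by $\det(I-\mathcal K)$. The bound on the rank-two pieces gives

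$$|\log\det(I-\mathcal K)|\le\sum_k|\operatorname{tr}\mathcal K^k|/k\le1 .$$

So the area expansion from time $-t$ to time 0 is constant on the disc up to a bounded factor.

*Change of variables.* Return to the original times, and regard $F(z_0)$ and $G(z_n)$ as functions of $z=z_t$. Let $H^-(z)\in\mathbb T^2$ consist of the two coordinates of $z_0$ that are constant along $L_0$. Let $\mathcal J^-$ be the Jacobian of this submersion. By volume preservation, $\mathcal J^-$ is the area expansion just estimated.

The disc through $z$ lies in a fibre of $H^-$. Its preimage at time 0 has radius at most $e^{-\kappa n/4}$, so $F$ varies on it by at most $\tau=2e^{-\kappa n/8}$. Define $H^+$, $\mathcal J^+$ and the stable discs in the same way from time $n$.

Divide the event into $\Theta$ classes, in each of which $z$, $L_t$ and $L'_t$ are within $\varrho^2$ of reference values. In linear coordinates along the two reference planes, each disc of the class contains a graph of slope at most $\frac12$ through its point. These graphs lie over a fixed ball of radius $\varrho/2$ in the corresponding plane.

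An unstable graph meets a stable graph at most once. Two graphs in the same fibre are equal or disjoint, since the set where they agree is open and closed. By transversality,

$$|\det D(H^-,H^+)|\ge\mathcal J^-\mathcal J^+/\Theta .$$

By bounded distortion, $F/\mathcal J^-$ at a point of the class is at most $\Theta$ times the integral of $(F+\tau)/\mathcal J^-$ over its graph. The same holds for $G$. The area formula therefore bounds the integral of $FG$ over the class by

$$\Theta\iint\Big(\int_{H^-=p}\frac{F+\tau}{\mathcal J^-}\Big)\Big(\int_{H^+=p'}\frac{G+\tau}{\mathcal J^+}\Big)dp\,dp' .$$

By the coarea formula this is at most $\Theta(\mathbb EF+\tau)(\mathbb EG+\tau)$. Summing over the classes and adding the discarded events completes the proof. ∎

## 7. Percentages of regular and chaotic motion

Put $X(i,k)=d(i,k)/(k-i)$ and $S(n)=\mathbb EX(0,n)$. The scales $n$, $h$ and $\ell$ below are powers of two. By superadditivity, $S$ is nondecreasing along them.

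**Proposition 11.** *$S(n)\le M^{-c/3}$ for every power of two $n$.*

*Proof.* Choose powers of two $n_1\asymp M^{c/2}$ and $N\asymp(\log M)^2$, and a fixed power of two $\Lambda\ge4C_1$. Put $\eta_1=\eta/(100C_1^2)$ and $\beta=(\log M)^{-A}$, with $A$ so large that

$$(2C_1)^{\log_2(\Lambda N)}\beta\le\eta_1/2 .$$

If $\psi$ vanishes on an interval, the solution starting on the leading $v$-axis stays within an angle $CM^{-1+c}$ of that axis. It loses at most $CM^{-1+c}$ per step. Hence $S(n)\le CM^{-c/2}$ for $n\le n_1$.

Now let $n>n_1$, and assume $S:=S(n/2)\le M^{-c/3}$.

*Step 1: transitions are summable over scales.* Let $X'$ and $X''$ be the values of $X$ on the two halves of $[0,2h)$. Write $X(0,2h)=\frac12(X'+X'')+\Delta$. Then $0\le\Delta\le2$, $\mathbb E\Delta=S(2h)-S(h)$, and

$$\mathbb EX(0,2h)^2\le\mathbb EX(0,h)^2-\tfrac14\mathbb E(X'-X'')^2+4\,\mathbb E\Delta .$$

Summing over $2h\le n/2$ gives

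$$\sum_h\mathbb E\big[(X'-X'')^2+\Delta^2\big]\le CS. \tag{14}$$

Let $\phi\in[0,1]$ be $4/\beta$-Lipschitz, equal to 1 on $[\beta/2,\eta/2]$ and to 0 outside $[\beta/4,\eta]$. Put $b(h)=\mathbb E\,\phi(X(0,h))^2$.

Let $X=X(0,Nh)$, and let $X_1$ and $X_N$ be the values on its first and last subintervals of length $h$. Put $D=\max(|X-X_1|,|X-X_N|)$. According as $4D/\beta\le\phi(X)/2$ or not, one of the two terms on the right bounds the left side in

$$\phi(X)^2\le4\phi(X_1)\phi(X_N)\mathbf 1_{\{X\le\eta\}}+64\beta^{-2}D^2 .$$

Proposition 10 applies to the first term, because $M^{O(h)}\le e^{\kappa Nh/8}$. By the Cauchy–Schwarz and Markov inequalities, $(\mathbb E\phi(X_1))^2\le4Sb(h)/\beta$. Since $\Theta S$ is small, for $n_1\le Nh\le n/2$ we obtain

$$b(Nh)\le\tfrac12b(h)+\Theta\,\mathbb ED^2+4e^{-\sqrt{Nh}} .$$

By (14), $\sum_h\mathbb ED^2\le C(\log N)^2S$. Also $b(h)\le4S/\beta$ for each of the first $\log_2N$ scales. So $\sum b(h)\le\Theta(S+M^{-1})$ over $n_1/N\le h\le n/2$.

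With $X'=X(-h,0)$ and $X''=X(0,h)$, define

$$F_h=\min\big(1,\ \phi(X')^2+4\beta^{-2}(X'-X'')^2\big).$$

This function equals 1 whenever one of $X',X''$ exceeds $\beta$ and the other is at most $\eta/4$. We have shown that

$$\sum_{n_1/N\le h\le n/4}\mathbb EF_h\le\Theta(S+M^{-1}). \tag{15}$$

*Step 2: losing growth on both sides requires two transitions.* Consider the scales $\ell=n_1\Lambda^k$. Call $t$ *safe* at scale $\ell$ if $X(t-\ell,t)\le\eta_1$ or $X(t,t+\ell)\le\eta_1$.

Suppose that 0 is safe at $\ell$ but not at $\Lambda\ell$, and that (11) holds on $[-\Lambda\ell,\Lambda\ell]$. By symmetry, assume $d(0,\ell)\le\eta_1\ell$. Then $d(-\Lambda\ell,0)\ge\eta_1\ell$, and (11) gives $d(\ell,\Lambda\ell)\ge\eta_1\ell$.

Divide time into cells of length $h=\ell/N$, and call a cell *heavy* if $X>\beta$ on it. By bisection and (11), a run of at most $\Lambda N$ cells with no heavy cell has defect at most

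$$(2C_1)^{\log_2(\Lambda N)}\big(\beta h+\sqrt{2\Lambda\ell}\,\big)<\eta_1\ell .$$

So there are heavy cells in both $[-\Lambda\ell,0)$ and $[\ell,\Lambda\ell)$. Take the nearest one on each side. By (11), the interval between them has defect at most $5C_1^2\eta_1\ell=\eta\ell/20$. It therefore contains at most $N/5$ cells with $X>\eta/4$.

Remove such cells from its two ends, until both end cells have $X\le\eta/4$. The remaining interval $[t_-,t_+)$ has length at least $4\ell/5$ and defect at most $\eta(t_+-t_-)$. Moreover $F_h(z_{t_-})=F_h(z_{t_+})=1$.

There are at most $(2\Lambda N)^2$ choices of $t_\pm$. By Proposition 10 and Corollary 6, the probability that 0 is safe at $\ell$ but not at $\Lambda\ell$ is at most

$$\Theta(\mathbb EF_h)^2+e^{-\sqrt\ell/2}.$$

Let $U$ be the set of times that are unsafe at some scale up to $2\Lambda n$. Only scales $h\le2n/N$ occur in the estimate just proved. By (15) and Markov's inequality at the scale $n_1$,

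$$\mathbb P(0\in U)\le\Theta\big(M^{-c/2}+S^2\big). \tag{16}$$

*Step 3: safe times control the defect.* Fix a small constant $\epsilon_1$. Call $t$ *typical* if $\psi=0$ on $[t-n_1,t]$ and, for every integer $r$ with $n_1\le r\le2n$:

- at most $\epsilon_1r$ times of $[t-r,t)$ belong to $U$;
- (11) holds on $[t-r,t]$.

By the maximal ergodic inequality and Corollary 6,

$$\mathbb P(t\text{ is not typical})\le C\,\mathbb P(0\in U)+CM^{-c/2}.$$

Let $t$ be typical and fix $r$. Use safety at the scale $\ell\in[r,\Lambda r)$. Each $t'\in[t-r,t)\setminus U$ has $d(t-r,t')\le\eta_1\Lambda r$ or $d(t',t)\le\eta_1\Lambda r$.

Take the last time in $[t-r,t]$ with the first property and the first time with the second. Either the two corresponding intervals cover $[t-r,t)$, or the times between them all lie in $U$. Two applications of (11) give

$$d(t-r,t)\le C_1^2\big(2\eta_1\Lambda r+2\epsilon_1r+C\sqrt r\,\big)\le cr .$$

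Let $y_r$ be the most expanded unit output vector of $A_{t-r,t}$. By (F1), $y_r$ and $y_{r+1}$ make an angle at most $M^{1-r+O(c)r}$. Since $\psi=0$ on $[t-n_1,t]$, the vector $y_{n_1}$ is within $CM^{-1+c}$ of the $v_t$-axis. So the same holds for all $y_r$ with $n_1\le r\le2n$, and

$$\log|A_ty_r|\ge w_t-CM^{-1+c}.$$

For $0\le t<n$ we have

$$\log\|A_{-n,t+1}\|-\log\|A_{-n,t}\|\ge\log|A_ty_{t+n}| .$$

The left side is always at least $-w_t$, and its sum over these $t$ is at most $\log\|A_{0,n}\|$. Taking expectations and using (16),

$$S(n)\le2\,\mathbb P(0\text{ is not typical})+CM^{-c}\le\Theta\big(M^{-c/2}+S^2\big)\le M^{-c/3}.$$

This closes the induction. ∎

**Proof of the Theorem.** Let $n\to\infty$ along powers of two. Then $n^{-1}\log\|A_{0,n}\|\to\sigma_1$ and $n^{-1}\log s_2(A_{0,n})\to\sigma_2$, boundedly and almost everywhere [4]. Positivity of $\gamma(K)$ is part of Lemma 7.

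(a) By Proposition 11 and Corollary 9, with probability at least $1-M^{-c/4}$ we have $d(0,n)\le\eta n$ and none of the exceptional events of Corollary 9 occurs. On this set $\|A_{0,n}\|\ge M^{n/2}$, and (12) gives $s_2(A_{0,n})\ge e^{\gamma_1n/2}$. Fatou's lemma gives (a), with $\alpha=c/4$ and $\gamma_*=\gamma_1/2$.

(b) Choose a coordinate vector $\zeta$ with $|g\cdot\zeta|\ge\frac12$. Let $\chi$ range over the two coordinate vectors of the other degree of freedom. Then

$$\max_\chi|\bar\chi(n)|\asymp s_2(A_{0,n}). \tag{17}$$

The upper bound follows from $|Y(n)|\le\|\Lambda^2A_{0,n}\|$ and $|\zeta(n)|\ge\frac12\|A_{0,n}\|$. For the lower bound, add to the second singular input vector a bounded multiple of $Jg$ so that it becomes $\omega$-orthogonal to $\zeta$. Its wedge with $\zeta$ then has image of norm at least $\frac12\|\Lambda^2A_{0,n}\|$.

Now use blocks of a fixed length $T$. By (7), (F2) and Proposition 11, the blocks that are not good contribute at most $C(T+\log M)M^{-c/3}+o(1)$, as $n\to\infty$, to

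$$\mathbb E\,\big|n^{-1}\log|\bar\chi(n)|-\gamma(K)\big| .$$

For a block starting at $t$, cover the parameters at which $t$ is good by intervals $Q$ as in Lemma 8, with overlap at most two. The pair $(u_t,u_{t+1})$ is uniformly distributed and is almost constant on each $Q$. So Lemma 8 bounds the mean of $|T^{-1}(\text{centre growth})-\gamma(K)|$ on the event that the block is good. The bound is $C$ times the quantity in Lemma 7(ii), plus $C/T$, plus a term tending to zero as $M\to\infty$.

Let $n\to\infty$, then $M\to\infty$, then $T\to\infty$. With (17), this gives $\sigma_2\to\gamma(K)$ in $L^1$.

Finally, Proposition 11 gives

$$\mathbb E\,\Big|n^{-1}\log\|A_{0,n}\|-n^{-1}\sum_{t<n}w_t\Big|\le M^{-c/3}\log M .$$

The function $\log|2\cos2v|$ has mean zero. As $R$ and $M$ tend to infinity, $w_t-\log|B|$ is approximated in $L^1$ by $\max(\log|2\cos2v_t|,-R)$. Apply the same covering argument to block averages of this bounded function, using the law of large numbers in place of Lemma 7(ii). This gives $\sigma_1-\log|B|\to0$ in $L^1$. ∎
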